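\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theoremintro}{Theorem}
\newtheorem*{corollaryintro}{Corollary}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\p{{\mathbb P}}
\def\M{{\mathcal M}}
\def\NA{{\mathcal N}}
\def\LF{{\mathcal Q}}
\def\supp{\operatorname{supp}}
\def\Per{\operatorname{Per}}
\def\rat{\operatorname{Rat}}
\def\bif{\mathrm{bif}}

\title{Connectedness of bifurcation loci in the moduli space of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every degree $d\geq2$, the rational maps without attracting cycles form a connected subset of the moduli space. We also show that the bifurcation locus is connected, and more generally that the support of $T_\bif^k$ is connected for $k\leq 2d-3$. The support of the bifurcation measure $T_\bif^{2d-2}$ is identified with the closure of the local peak points of the set of maps without attracting cycles. It lies in one component of the closure of the set of maps whose Julia set is the sphere, and it is itself connected if the conjecture on invariant line fields holds.
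\end{abstract}

\maketitle

\section{Introduction.}

Fix $d\geq2$ and let $\M_d$ be the moduli space of degree $d$ rational maps, an affine variety of dimension $N=2d-2$. The Lyapunov exponent $L$ of the maximal entropy measure is a continuous plurisubharmonic function on $\M_d$. By a theorem of DeMarco \cite{De}, the support of $T_\bif=dd^cL$ is the bifurcation locus. The powers of this current, introduced by Bassanelli and Berteloot \cite{BB1}, define closed sets
$$\M_d=S_0\supset S_1\supset\cdots\supset S_N,\qquad S_k=\supp(T_\bif^k).$$
Several dense subsets of these loci are known. Maps with $k$ prerepelling critical points are dense in $S_k$ (Buff--Epstein \cite{BE} for $k=N$, Dujardin \cite{Du} in general). Gauthier \cite{G} proved that the same holds for maps with $k$ neutral cycles of prescribed multipliers, by placing products of copies of the boundary of the Mandelbrot set everywhere in $S_k$.

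These results are local, and they do not say how the small copies fit together. For quadratic polynomials the first global fact is the connectedness of the Mandelbrot set, due to Douady and Hubbard \cite{DH}. It extends to the connectedness locus of polynomials of higher degree \cite{BH,DP}. The proofs use the basin of infinity, for which there is no substitute in $\M_d$, and even $S_N$ is unbounded when $d=2$ \cite{BeG}. To our knowledge, the connectedness of the sets $S_k$ has not been established in any degree.

Let $\NA_j\subset\M_d$ be the closed set of classes of maps with at most $j$ attracting cycles, superattracting cycles included. The set $\NA_0$ contains $S_N$ and all maps whose Julia set is $\p^1$.

\begin{theoremintro}\label{tm1}
For every $d\geq2$, the set $\NA_0$ of degree $d$ rational maps without attracting cycles is connected. So is $\NA_j$ for every $j\geq1$.
\end{theoremintro}

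Denote by $\LF$ the closure of the set of non-Latt\`es maps whose Julia set is $\p^1$ and carries an invariant line field. This set is conjectured to be empty \cite{Mc2}.

\begin{theoremintro}\label{tm2}
Let $d\geq2$.
\begin{enumerate}
\item For $1\leq k\leq 2d-3$, the support of $T_\bif^k$ is connected. In particular, the bifurcation locus of $\M_d$ is connected.
\item There is a closed connected set $K$ with $S_N\subset K\subset S_N\cup\LF$. In particular, $S_N$ lies in a single component of the closure of the set of maps whose Julia set is $\p^1$, and $S_N$ is connected if $\LF$ is empty.
\end{enumerate}
\end{theoremintro}

We do not prove that $S_N$ is connected without the hypothesis on line fields. All other statements are unconditional. The case $k=1$ has the following consequence, which covers unbounded components and those with disconnected Julia sets.

\begin{corollaryintro}
Every stable component of $\M_d$, and in particular every hyperbolic component, has connected boundary.
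\end{corollaryintro}

For polynomials, Dujardin and Favre \cite{DF} showed that the support of the bifurcation measure is the Shilov boundary of the connectedness locus. The proof of Theorem \ref{tm1} uses a counterpart for rational maps. Call $f$ a \emph{local peak point} of a closed set $X\ni f$ if some holomorphic function $h$ defined near $f$ satisfies $h(f)=1$ and $|h|<1$ on $X\setminus\{f\}$.

\begin{theoremintro}\label{tm3}
The support of the bifurcation measure of $\M_d$ is the closure of the set of local peak points of $\NA_0$.
\end{theoremintro}

The proofs proceed by slicing. Prescribing $N-1$ generic neutral multipliers cuts out algebraic curves in $\M_d$. We pass from these curves to $\M_d$ one dimension at a time. A disconnection would split $T_\bif$ into two currents with positive volumes and zero mixed volume, which is forbidden by the Hodge type inequality of Darvas, Di Nezza and Lu \cite{DDL}. This step is modelled on the proof of the connectedness of ample divisors by the Hodge index theorem; see also \cite{FS} for supports of currents on projective space.

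The main difficulty is on the curves, and it comes from non-compactness. The maps with an attracting cycle form discs, and a disc which reaches infinity at two boundary points could cut the curve in two. We show that there is at most one such point. First, an estimate on quadratic differentials shows that degeneration requires a resonance among the multipliers. This is a quantitative form of Epstein's contraction argument \cite{E1}. Next, the pinching theorem of Cui and Tan \cite{CT} turns a degeneration into a circuit of periodic internal rays. Finally, two such circuits would have to cross.

Degenerations of hyperbolic components have been studied by Epstein \cite{E2}, Nie and Pilgrim \cite{NP}, and Dudko and Luo \cite{DL}, who proved boundedness for various classes of components. The relation between separating graphs and divergent pinching goes back to Makienko and to Tan \cite{T}. Here we have to treat all components of disjoint type, bounded or not.

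Section 2 collects the results that we quote. Section 3 deals with curves. The three theorems are proved in Section 4.

\section{Preliminaries.}

We fix a closed embedding $\M_d\subset\C^M$ defined over $\Q$, with coordinates $z=(z_1,\ldots,z_M)$. We do not distinguish between a map and its class.

\subsection{Multipliers of cycles.}
For $n\geq1$ let $p_n(f,w)$ be the multiplier polynomial of period $n$ (see \cite[Chapter 4]{Si}). It is monic in $w$, and its coefficients are regular functions on $\M_d$ defined over $\Q$. Its roots other than $1$ are the multipliers of the cycles of exact period $n$, one root for each cycle. The root $1$ occurs only in the presence of a parabolic cycle. We set $\Per_n(w)=\{p_n(\cdot,w)=0\}$.

\begin{theorem}[Shishikura \cite{Sh}]\label{FS}
The number of non-repelling cycles of a degree $d$ rational map, plus twice the number of its cycles of Herman rings, is at most $N$.
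\end{theorem}

\begin{theorem}[McMullen \cite{Mc1}]\label{McM}
There is $n_0$ such that the map $\sigma$ given by the coefficients of $p_1,\ldots,p_{n_0}$ is finite-to-one outside the algebraic subset of $\M_d$ formed by the flexible Latt\`es maps.
\end{theorem}

\subsection{Bifurcation currents.}
We use two results about the sets $S_k$.

\begin{theorem}[Gauthier {\cite[Theorem 1]{G}}]\label{Ga}
Let $1\leq k\leq N$ and $\theta_1,\ldots,\theta_k\in\partial\D\setminus\{1\}$. Then $S_k$ is the closure of the set of maps having $k$ distinct cycles with multipliers $\theta_1,\ldots,\theta_k$.
\end{theorem}

\begin{theorem}[Buff--Gauthier \cite{BG}]\label{BuG}
Flexible Latt\`es maps belong to $S_N$.
\end{theorem}

Theorems \ref{FS} and \ref{Ga} give $S_N\subset\NA_0$. By \cite{BB2} and \cite[Theorem 3.1]{GOV},
\begin{equation}\label{approx}
L=\lim_{n\to\infty}\frac{1}{d^n}\int_0^{2\pi}\log|p_n(\cdot,e^{it})|\,\frac{dt}{2\pi}
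\end{equation}
locally uniformly on $\M_d$. We also have
\begin{equation}\label{growth}
L\leq C\log(2+\|z\|).
\end{equation}
Indeed, $L(f)\leq\log\sup\|Df\|$ for any representative $f$. The infimum of $\sup\|Df\|$ over a conjugacy class is a locally bounded semi-algebraic function on $\M_d$, so it grows at most polynomially.

In the next statement, brackets denote non-pluripolar products.

\begin{theorem}[Darvas--Di Nezza--Lu {\cite[Theorem B]{DDL}}]\label{Hodge}
If $T_1,\ldots,T_m$ are closed positive $(1,1)$-currents on a compact connected K\"ahler manifold of dimension $m$, then
$$\int\langle T_1\wedge\cdots\wedge T_m\rangle\geq\prod_{i=1}^m\Big(\int\langle T_i^m\rangle\Big)^{1/m}.$$
\end{theorem}

\subsection{Neutral varieties.}
Say that $\theta\in\partial\D$ is a \emph{Cremer number} if every cycle of multiplier $\theta$ of a degree $d$ rational map is a Cremer cycle. Such numbers form a residual subset of $\partial\D$ \cite[\S11]{Mi1}. A tuple of Cremer numbers is \emph{admissible} if its entries are algebraically independent over $\Q$. Given an admissible tuple $\theta$, the set of $w$ such that $(\theta,w)$ is admissible is dense in $\partial\D$.

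\begin{definition}
A \emph{neutral variety of order $k$} is an irreducible component of $\Per_{n_1}(\theta_1)\cap\cdots\cap\Per_{n_k}(\theta_k)$, where $\theta=(\theta_1,\ldots,\theta_k)$ is admissible. The neutral variety of order $0$ is $\M_d$. For $k=N-1$ and $k=N$ we speak of \emph{neutral curves} and \emph{neutral points}.
\end{definition}

By Theorem \ref{Ga}, $S_k$ is the closure of the union of the neutral varieties of order $k$.

\begin{lemma}\label{neutral}
Let $Y$ be a neutral variety of order $k$, with multipliers $\theta$.
\begin{enumerate}
\item $\dim Y=N-k$.
\item If $k<N$ and $(\theta,w)$ is admissible, the irreducible components of $Y\cap\Per_n(w)$ are neutral varieties of order $k+1$.
\item $Y$ contains a neutral point.
\item If $Y$ is a curve, no further non-repelling cycle has constant multiplier on a non-empty open subset of $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
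The set $\{(f,w)\in\M_d\times\C^k\,;\,p_{n_i}(f,w_i)=0\text{ for all }i\}$ is defined over $\Q$ and is finite over $\M_d$. Its fiber over the generic point $\theta$ of $\C^k$ therefore has dimension at most $N-k$. Since it is given by $k$ equations, we obtain (1), and (2) follows.

If $\dim Y>0$, then $\sigma$ is not constant on $Y$, by Theorem \ref{McM}. Hence there is $n$ such that $Y\cap\Per_n(w)\neq\emptyset$ for infinitely many $w$, and thus for all but finitely many. With (2), this gives (3) by induction. A cycle as in (4) would persist on all of $Y$. Taking $w$ generic in $\D$, we would get a map with $N+1$ non-repelling cycles.
\end{proof}

\subsection{Components of disjoint type and pinching.}\label{secpinch}
A map with $N$ distinct attracting cycles is hyperbolic, and each cycle attracts exactly one critical point, which is simple. Number the cycles and let $n_1,\ldots,n_N$ be their periods. The multipliers parametrize the hyperbolic component (see \cite{Mi2,GOV}). That is, there is a holomorphic map
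$$\Psi:\D^N\longrightarrow\M_d$$
onto the component such that the $i$-th cycle of $\Psi(w)$ has multiplier $w_i$. Every deformation of such a map through hyperbolic maps has the form $\Psi(w(t))$, where $w(t)$ lists the multipliers.

Let $g=\Psi(0)$. Each Fatou component of $g$ that meets the $i$-th cycle has internal rays, and $g^{n_i}$ doubles their angles. For $r\in\Q/\Z$, let $R_r\subset\R/\Z$ be the unique cycle of the doubling map on which it preserves the cyclic order and has rotation number $r$. Let $\Gamma_i(r)$ be the union, over these $n_i$ Fatou components, of the closed internal rays with angles in $R_r$. It is a finite graph, whose vertices are the points of the $i$-th cycle and the landing points of the rays. A \emph{circuit} is a Jordan curve contained in a graph.

\begin{theorem}[Cui--Tan]\label{pinch}
Let $I\subset\{1,\ldots,N\}$, let $r_i\in\Q/\Z$ for $i\in I$, and let $w\in(\D^*)^N$. Assume that $\bigcup_{i\in I}\Gamma_i(r_i)$ contains no circuit. Then there is a path $w(t)$ in $\D^N$ such that $w_i(t)\to e^{2\pi \mathrm{i}r_i}$ for $i\in I$, $w_i(t)=w_i$ for $i\notin I$, and $\Psi(w(t))$ converges in $\M_d$.
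\end{theorem}

This is a special case of \cite[Theorem 1.5]{CT}, which states that a pinching path of a geometrically finite map converges when it is supported on a non-separating multi-annulus. To apply it, take for each $i\in I$ an annulus in the quotient torus of the $i$-th basin of $\Psi(w)$. Choose it to avoid the critical orbit, and so that its core lifts to arcs which issue from the periodic point and are permuted with rotation number $r_i$. These arcs land at the boundary points with angles in $R_{r_i}$. Their closures therefore form a graph isomorphic to $\bigcup_{i\in I}\Gamma_i(r_i)$. This graph is a forest containing no critical value, so neither it nor its preimages separate the sphere. Pinching sends the multipliers of index $i\in I$ to $e^{2\pi \mathrm{i}r_i}$ and is conformal on the other basins.

\section{Attracting discs in neutral curves.}

The goal of this section is the one-dimensional case of our results.

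\begin{theorem}\label{curve}
Let $C$ be a neutral curve. Then $\NA_0\cap C$ is connected and is contained in $S_N\cup\LF$.
\end{theorem}

Until Section \ref{secproof}, we fix $\Psi$, $g$ and $n_1,\ldots,n_N$ as in Section \ref{secpinch}.

\subsection{Non-resonant radii are bounded.}
A point $x\in(\partial\D)^N$ is \emph{resonant} if some $x_i$ is a root of unity, or if $x_ix_j=1$ for some $i\neq j$ with $n_i=n_j$.

\begin{proposition}\label{radial}
If $x$ is not resonant, then $\Psi(e^{-t}x)$ stays bounded in $\M_d$ as $t\to0^+$.
\end{proposition}

We represent $\Psi(e^{-t}x)$ by $f_t=\phi_t\circ f_1\circ\phi_t^{-1}$, where the quasiconformal map $\phi_t$ reads $z|z|^{t-1}$ in the linearizing coordinates. The velocity of this deformation at time $t$ is an $f_t$-invariant Beltrami form $\nu_t$ with $|\nu_t|\leq1/(2t)$.

For $f=f_t$, let $E$ be the union of the attracting cycles and of one repelling cycle of period at least $3$, transported by $\phi_t$. Let $V$ be the set of critical values. It has $N$ points and is disjoint from $E$. We use two spaces of meromorphic quadratic differentials on $\p^1$:
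\begin{itemize}
\item $\mathsf Q$ consists of those whose poles are simple and lie in $E\cup V$;
\item $\widehat{\mathsf Q}$ consists of those which are holomorphic outside $E$, have at most simple poles on the repelling cycle, and read $(c_iz^{-2}+O(z^{-1}))\,dz^2$ at each point of the $i$-th attracting cycle, with one coefficient $c_i=c_i(q)$ for the whole cycle.
\end{itemize}
Both have dimension $\#E+N-3$, and $\nabla q=q-f_*q$ defines a linear map $\nabla:\widehat{\mathsf Q}\to\mathsf Q$. We write $\|\varphi\|=\int|\varphi|$.

\begin{lemma}\label{mass}
The map $\nabla$ is an isomorphism. For $q\in\widehat{\mathsf Q}$ and $F=f^n$ we have
\begin{equation}\label{loss}
\int\big(F_*|q|-|F_*q|\big)\leq\|q-F_*q\|\leq n\|\nabla q\|
\end{equation}
and
\begin{equation}\label{pairing}
\Big|\int\nu_t\,\nabla q\Big|\leq\pi\sum_i|c_i(q)|.
\end{equation}
\end{lemma}

\begin{proof}
For each $i$, take a small linearizing disc at a point of the $i$-th cycle, together with its first $n_i-1$ images. Let $D$ be the union of all these discs, so that $f(D)\subset D$. Then
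$$\int_{\p^1\setminus D}\big(F_*|q|-|F_*q|\big)+\int_{F^{-1}(D)\setminus D}|q|=\int_{\p^1\setminus D}\big(|q|-|F_*q|\big)\leq\|q-F_*q\|.$$
Both integrands on the left are non-negative. Thus $\nabla q=0$ forces $q$ to vanish on an open set, and $\nabla$ is an isomorphism. Letting $D$ shrink, and using that $f_*$ does not increase the norm, we get \eqref{loss}.

By invariance of $\nu_t$,
$$\int_{\p^1\setminus D}\nu_t\,\nabla q=\int_{f^{-1}(D)\setminus D}\nu_t\,q.$$
The set $f^{-1}(D)\setminus D$ consists of small discs on which $q$ is holomorphic and of one fundamental annulus for each cycle. Such an annulus has area $2\pi t$ for $|dz/z|^2$. Letting $D$ shrink gives \eqref{pairing}.
\end{proof}

\begin{lemma}\label{key}
If $x$ is not resonant, there is $C$ such that $|c_i(q)|\leq C\|\nabla q\|$ for all $i$, all small $t>0$ and all $q\in\widehat{\mathsf Q}$.
\end{lemma}

\begin{proof}
Suppose not. Among the indices for which the estimate fails, choose $i$ with $n_i$ minimal. There are $t_k\to0$ and differentials $q_k$ with $c_i(q_k)=1$ and $\|\nabla q_k\|\to0$. Put $F_k=f_{t_k}^{n_i}$. Let $\alpha$ be a point of the $i$-th cycle, and let $\lambda_k\to x_i$ be its multiplier. We identify the sets $E$ for different $k$ by means of $\phi_{t_k}$, and we extract subsequences freely.

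\emph{Step 1: scales.} Choose $\beta\in E\setminus\{\alpha\}$ and a coordinate in which $\alpha=0$ and $\beta=\infty$. Write
$$q_k=u_k(z)\frac{dz^2}{z^2},\qquad F_k(z)=\lambda_kz\,v_k(z).$$
The rational functions $u_k,v_k$ have bounded degree and equal $1$ at $0$. Each is a product of factors $(1-z/b)^{\pm1}$. We may assume that all ratios between the points $b$ and the points of $E\setminus\{\alpha,\beta\}$ converge in $\p^1$. These points then fall into finitely many groups of comparable points, which we call \emph{scales} and order by size.

A scale, represented by a sequence $s_k$, is \emph{trivial} if, for $u_k$ and for $v_k$, the product of the factors belonging to it tends to $1$ in the variable $z/s_k$, away from a finite set. In that case each of the two products has as many zeros as poles, so it tends to $1$ uniformly on $\{|z|\geq R|s_k|\}\cup\{\infty\}$ for $R$ large.

\emph{Step 2: the first non-trivial scale.} Suppose that $s_k$ represents the smallest non-trivial scale. In the variable $z/s_k$, and away from a finite set, $q_k$ and $F_k$ converge locally uniformly to
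$$Q=u(z)\frac{dz^2}{z^2},\qquad G(z)=x_iz\,v(z).$$
Here $u,v$ are rational, $u(0)=v(0)=1$ and $(u,v)\neq(1,1)$.

Let $\gamma$ be the inverse branch of $G$ fixing $0$. On a small disc $W$ close to $0$ and in general position, $\gamma$ is a limit of inverse branches $\gamma_k$ of $F_k$. On $W$,
$$0\leq|\gamma_k^*q_k|+|F_{k*}q_k-\gamma_k^*q_k|-|F_{k*}q_k|\leq F_{k*}|q_k|-|F_{k*}q_k|.$$
By \eqref{loss}, the right-hand side and $q_k-F_{k*}q_k$ tend to $0$ in $L^1$. Hence $|\gamma^*Q|+|Q-\gamma^*Q|=|Q|$ on $W$. The meromorphic function $\gamma^*Q/Q$ is then real on $W$, hence constant. Its value at $0$ is $1$, so $G^*Q=Q$.

If $\deg G\geq2$, this is contradicted at any repelling periodic point of $G$ which is neither a zero nor a pole of $Q$. So $G$ is a M\"obius map, conjugate to the irrational rotation by $x_i$. If $a$ is its second fixed point, invariance forces
$$Q=\frac{dz^2}{z^2(1-z/a)^2}.$$
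We have $a\neq\infty$, because $(u,v)\neq(1,1)$. The pole $a$ is a limit of poles of the rescaled $q_k$. Therefore
$$E_\beta=\{e\in E\,;\,z(e)/s_k\to a\}$$
is non-empty. It contains neither $\alpha$ nor $\beta$.

\emph{Step 3: changing $\beta$.} Pick $\beta'\in E_\beta$ and use the coordinate $z'=z/(1-z/z(\beta'))$. At sizes $o(s_k)$ the coordinates $z$ and $z'$ are asymptotic. At size $s_k$, the limits $Q$ and $G$ become $dz'^2/z'^2$ and $x_iz'$. Hence all scales of size $O(s_k)$ are trivial in the new coordinate. If there is a non-trivial scale, it is much larger than $s_k$, and so $E_{\beta'}\subset E_\beta\setminus\{\beta'\}$. After finitely many changes, we reach a point $\beta$ for which all scales are trivial.

\emph{Step 4: conclusion.} For this $\beta$ we have $u_k(\infty)\to1$ and $v_k(\infty)\to1$. The first limit shows that $\beta$ belongs to an attracting cycle, say the $j$-th, and that $c_j(q_k)\to1$. So the estimate fails for $j$, and $n_j\geq n_i$. The second limit shows that $F_k$ fixes $\beta$, with multiplier tending to $1/x_i$. Thus $n_j=n_i$ and $x_ix_j=1$. If $j=i$, this means $x_i=\pm1$. In all cases $x$ is resonant.
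\end{proof}

\begin{proof}[Proof of Proposition \ref{radial}]
The maps $\phi_t$ define a path in the Teichm\"uller space of $(\p^1,E\cup V)$. Its speed is $\sup\{|\int\nu_t\varphi|\,;\,\varphi\in\mathsf Q,\ \|\varphi\|=1\}$, which is bounded for small $t$ by Lemmas \ref{mass} and \ref{key}. Hence, for $t\leq1$, $\phi_t$ is isotopic relative to $E\cup V$ to a quasiconformal map $h_t$ of uniformly bounded dilatation.

Lifting the isotopy, we get $\tilde h_t$ with the same dilatation, such that $f_t=h_t\circ f_1\circ\tilde h_t^{-1}$ and $\tilde h_t=h_t=\phi_t$ on $E$. Normalize $\phi_t$ to fix three points of $E$. Then $h_t$ and $\tilde h_t$ stay in a compact family of homeomorphisms, so $f_t$ stays in a compact subset of $\rat_d$.
\end{proof}

\subsection{Circuits of internal rays.}
Fix an index $i$. A \emph{pure} graph of rotation number $r$ is $\Gamma_i(r)$. A \emph{mixed} graph of rotation number $r$ is $\Gamma_i(r)\cup\Gamma_j(-r)$, where the \emph{partner} $j\neq i$ satisfies $n_j=n_i$.

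\begin{lemma}\label{planar}
Let $\Gamma,\Gamma'$ be two such graphs, with rotation numbers $r\neq r'$. If at least one is mixed, assume that $r$ and $r'$ have different denominators. If both are mixed, assume also that their partners are different. Then $\Gamma$ and $\Gamma'$ cannot both contain a circuit meeting the $i$-th cycle.
\end{lemma}

\begin{proof}
Suppose that they do. The map $g$ sends each graph homeomorphically onto itself and preserves the cyclic order of its edges at each vertex. So both graphs have a circuit through one and the same point $a$ of the $i$-th cycle. In particular, the denominators $m,m'$ of $r,r'$ are at least $2$. Put $h=g^{n_i}$. We begin with three observations.

(a) \emph{The $m$ rays of $\Gamma$ at $a$ enter a single component $X$ of $\Gamma\setminus\{a\}$.} Index them cyclically by $\Z/m\Z$. The partition given by the components is invariant under $h$, so it is the partition into the cosets of a subgroup. This subgroup is non-trivial because of the circuit. Two distinct cosets would be interlaced, which the Jordan curve theorem forbids. We define $X'$ in the same way.

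(b) \emph{If $X$ meets the $i$-th cycle, then $r=1/2$.} The map $h$ induces an automorphism of the connected plane graph $X\cup\{a\}$ which preserves cyclic orders. By coning off the faces, we realize it by an orientation preserving homeomorphism of the sphere of finite order, hence by a topological rotation. A second point of the $i$-th cycle is a second fixed point, at which the rotation number is again $r$. The rotation numbers at the two poles of a rotation are opposite, so $r=-r$.

(c) \emph{The sets $R_r$ and $R_{r'}$ are linked.} A gap of $R_r$ of length less than $1/2$ is mapped by doubling onto a different gap, and no gap has length $1/2$. So at most one gap contains a non-empty invariant set, namely the gap containing $0$. The same holds for $R_{r'}$. If the two sets were unlinked, each would lie in the gap of the other that contains $0$. They would then lie in disjoint subintervals of $(0,1)$. This is impossible, since both have points on each side of $1/2$.

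By (a) and (c), some circuit of $X\cup\{a\}$ separates the germs at $a$ of two rays of $\Gamma'$. Hence $X\cap X'\neq\emptyset$. The two graphs have no edge in common, so $X$ and $X'$ share a vertex $b$. By (b) and the hypothesis on partners, $b$ is a landing point.

The edges of $\Gamma$ have period $n_im$ under $g$, and those of $\Gamma'$ have period $n_im'$. Periodic rays with a common landing point have the same period, so $m=m'$. Therefore both graphs are pure, and $m\geq3$ because $r\neq r'$. By (a) and (b), all the $2m$ rays at $a$ land at $b$. Then $h$ fixes $b$ and is injective near $b$, so it preserves the cyclic order of these $2m$ rays. This gives $r=r'$, a contradiction.
\end{proof}

\subsection{An attracting disc has at most one boundary point at infinity.}
Let
$$\mathcal X=\{(f,w)\in\M_d\times\C^N\,;\,p_{n_i}(f,w_i)=0\text{ for }1\leq i\leq N\}.$$
The graph of $\Psi$ lies in an irreducible component $\mathcal X_0$ of $\mathcal X$, which has dimension $N$ and is defined over $\overline\Q$. Choose a non-zero $\Delta\in\overline\Q[w]$ such that $\mathcal X_0\to\C^N$ is a finite unramified covering over $\{\Delta\neq0\}$.

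Let $\theta=(\theta_2,\ldots,\theta_N)$ be admissible. The polynomial $\Delta(\cdot,\theta)$ is not zero. If $\omega\in\overline\D$ is not one of its roots, then $\Psi$ extends holomorphically to a neighborhood of $(\omega,\theta)$, and we put
$$\psi(\omega)=\Psi(\omega,\theta).$$
This is a single-valued branch of an algebraic map. At each of the finitely many remaining points of $\overline\D$, it either extends continuously or tends to infinity. In the second case we call the point a \emph{pole}.

\begin{proposition}\label{onepole}
The map $\psi$ has at most one pole on $\partial\D$.
\end{proposition}

\begin{proof}
Let $\omega\in\partial\D$ be a pole and put $x=(\omega,\theta)$. Since $\Delta(x)=0$, the point $x$ has transcendence degree $N-1$. So it lies on a unique irreducible hypersurface $\Sigma$ defined over $\overline\Q$, and it is a generic point of $\Sigma$. Near $x$, both $\Sigma$ and $\{\Delta=0\}$ are the graph $w_1=\eta(w')$ of an algebraic function of $w'=(w_2,\ldots,w_N)$.

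The intersection of a small ball around $x$ with $\D^N\setminus\Sigma$ is connected. On this set $\Psi$ therefore has a single Puiseux expansion
$$\Psi=\tau^{-\kappa}\big(a(w')+O(\tau)\big),\qquad\tau^e=w_1-\eta(w'),$$
where $a\not\equiv0$ is holomorphic near $\theta$, with values in $\C^M$. We have $\kappa>0$, because $\omega$ is a pole. The components of $a$ are algebraic over $\overline\Q(w')$. A non-zero one cannot vanish at $\theta$, for otherwise the constant term of its irreducible equation would vanish at $\theta$. Thus $a(\theta)\neq0$, and
\begin{equation}\label{wall}
\Psi(w)\to\infty\quad\text{whenever $w\in\D^N$ tends to a point of $\Sigma$ close to $x$.}
\end{equation}
By Proposition \ref{radial}, $x$ is resonant. Since $\theta$ is admissible, there are two cases.

\emph{Case 1: $\omega=e^{2\pi\mathrm{i}r}$ with $r$ rational.} Then $\Sigma=\{w_1=\omega\}$. Apply Theorem \ref{pinch} with $I=\{1\}$ and $w'$ close to $\theta$. By \eqref{wall}, the pure graph $\Gamma_1(r)$ contains a circuit.

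\emph{Case 2: $\omega=1/\theta_j$ and $n_j=n_1$.} Then $\Sigma=\{w_1w_j=1\}$. Apply Theorem \ref{pinch} with $I=\{1,j\}$. By \eqref{wall}, the mixed graph $\Gamma_1(r)\cup\Gamma_j(-r)$ contains a circuit for every rational $r$ with $e^{2\pi\mathrm{i}r}$ close to $\omega$. By Lemma \ref{planar} for the index $j$, the graph $\Gamma_j(-r)$ contains a circuit for at most one $r$. So there are $r$ with arbitrarily large denominator for which the mixed graph has a circuit meeting the first cycle.

Two distinct poles in Case 2 have different partners. Hence two distinct poles, in any combination of the two cases, contradict Lemma \ref{planar}.
\end{proof}

\subsection{Proof of Theorem \ref{curve}.}\label{secproof}
Let $n_2,\ldots,n_N$ and $\theta=(\theta_2,\ldots,\theta_N)$ be the periods and multipliers defining $C$. Let $\pi:\widetilde C\to C$ be the normalization and let $\mathcal A=\pi^{-1}(C\setminus\NA_0)$.

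We first describe a component $\Omega$ of $\mathcal A$. By Theorem \ref{FS}, each map in $\Omega$ has exactly one attracting cycle. Let $n_1$ be its period. Its multiplier $\rho:\Omega\to\D$ is holomorphic, and it is not constant by Lemma \ref{neutral}(4). Choose $y\in\Omega$ such that $(\rho(y),\theta)$ has algebraically independent coordinates. Then $(\pi(y),\rho(y),\theta)$ is a generic point of a component of $\mathcal X$, and near this point $\mathcal X$ is the graph of a holomorphic function of $w$. For $w\in\D^N$, the values of this function have $N$ attracting cycles. So it agrees there with the parametrization $\Psi$ of a hyperbolic component, and $\psi\circ\rho=\pi$ near $y$.

It follows that $\psi$ takes its values in $C$. It lifts to a continuous map $\tilde\psi$ from $\overline\D$ to the smooth compactification of $\widetilde C$, holomorphic on $\D$. The points sent outside $\widetilde C$ form the finite set $P$ of poles. For $\omega\in\D\setminus P$, the unique attracting cycle of $\psi(\omega)$ has multiplier $\omega$. Since attracting cycles persist, $\psi(\omega)$ has no attracting cycle when $\omega\in\partial\D\setminus P$. So the connected open set $\tilde\psi(\D\setminus P)$ is closed in $\mathcal A$, and
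$$\Omega=\tilde\psi(\D\setminus P),\qquad\partial\Omega=\tilde\psi(\partial\D\setminus P).$$
By Proposition \ref{onepole}, the boundary $\partial\Omega$ in $\widetilde C$ is connected.

Now let $\widetilde C\setminus\mathcal A=A\sqcup B$, with $A$ and $B$ closed. Each $\partial\Omega$ lies in one of the two sets, and we add $\Omega$ to that set. The enlarged sets are still closed, because a disc which meets both $\Omega$ and its complement meets $\partial\Omega$. They partition the connected surface $\widetilde C$, so $A$ or $B$ is empty. Thus $\NA_0\cap C$ is connected.

It remains to prove the inclusion. For $\omega\in\partial\D\setminus P$ different from $1,\theta_2,\ldots,\theta_N$, Theorem \ref{Ga} gives $\psi(\omega)\in S_N$. The sets $\partial\Omega$ are dense in $\partial\mathcal A$, so $\pi(\partial\mathcal A)\subset S_N$.

On the interior of $\widetilde C\setminus\mathcal A$ there are no attracting cycles, so the family is stable \cite{MSS}. Neutral cycles are persistent there. By Lemma \ref{neutral}(4), they are the $N-1$ prescribed Cremer cycles. Theorem \ref{FS} rules out Herman rings. By the classification of Fatou components and the absence of wandering domains, the Julia set is $\p^1$. The holomorphic motion then gives quasiconformal conjugacies which are not conformal, hence invariant line fields. Maps with a Cremer cycle are not Latt\`es maps, so this interior is mapped into $\LF$. \qed

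\section{From curves to the moduli space.}

\subsection{A connectedness principle.}

\begin{proposition}\label{principle}
Let $K\supset S_N$ be a closed subset of $\M_d$ whose intersection with every neutral curve is connected. If $K=A\sqcup B$ with $A$ and $B$ closed, then $S_N\subset A$ or $S_N\subset B$.
\end{proposition}

\begin{proof}
For a neutral variety $Y$ of dimension $m$, let $\mu_Y$ be the measure $(dd^cL)^m$ on the regular part $Y^\circ$ of $Y$. For $m=0$ it is the Dirac mass. We prove by induction on $m$ that $\mu_Y$ is carried by $A$ or by $B$. This is clear for $m=0$. The case $Y=\M_d$ is the proposition, since $T_\bif^N$ gives no mass to the singular locus.

Let $m\geq1$ and let $T=dd^cL$ on $Y^\circ$. Fix $n$. Outside a finite set of values of $w$, the current $dd^c\log|p_n(\cdot,w)|$ on $Y^\circ$ is well defined and depends continuously on $w$. By Lemma \ref{neutral}(2), for a dense set of $w\in\partial\D$ it is a positive combination of integration currents $[H]$, where the $H\subset Y$ are neutral varieties of dimension $m-1$. By \eqref{approx}, $T$ is therefore a limit of finite positive combinations $D_l$ of such currents.

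Write $D_l=D_l^A+D_l^B$, sorting the varieties $H$ according to which of the two sets carries $\mu_H$. After extraction, we obtain closed positive currents with
$$T=T_A+T_B.$$
Their local potentials are upper semicontinuous and have a continuous sum, so they are continuous. The measure $[H]\wedge T^{m-1}$ is the restriction of $\mu_H$ to $Y^\circ$. Since $L$ is continuous, $D_l^A\wedge T^{m-1}$ converges to $T_A\wedge T^{m-1}$, which is thus carried by $A$. Likewise $T_B\wedge T^{m-1}$ is carried by $B$.

If $m=1$, this shows that $\mu_Y$ is carried by the connected set $K\cap Y$, and we are done. Let $m\geq2$. For $0<i<m$, the measure $T_A^i\wedge T_B^{m-i}$ is dominated both by $T_A\wedge T^{m-1}$ and by $T_B\wedge T^{m-1}$, so it vanishes. Hence
$$\mu_Y=T_A^m+T_B^m,$$
and the two terms are carried by $A$ and by $B$.

Embed $Y^\circ$ in a connected smooth projective variety as the complement of a divisor. By \eqref{growth}, adding to $L$ a large multiple of $\log|s|$, where $s$ is a local equation of the divisor, gives a function which is locally bounded above. It extends as a plurisubharmonic function, so $T$ has finite mass. By the Skoda--El Mir theorem, $T_A$ and $T_B$ extend by zero to closed positive currents. Their non-pluripolar products are the products computed on $Y^\circ$. Since $T_A^{m-1}\wedge T_B=0$, Theorem \ref{Hodge} gives $T_A^m=0$ or $T_B^m=0$.
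\end{proof}

\subsection{The supports of the bifurcation currents.}

\begin{proof}[Proof of Theorem \ref{tm2}]
(1) Let $1\leq k\leq N-1$ and $S_k=A\sqcup B$, with $A$ and $B$ closed. Every neutral curve is contained in $S_k$. By Proposition \ref{principle}, we may assume $S_N\subset A$. A neutral variety of order $k$ is connected, lies in $S_k$, and meets $S_N$ by Lemma \ref{neutral}(3). So it lies in $A$. These varieties are dense in $S_k$, hence $B=\emptyset$.

(2) Let $K$ be the closure of the union of $S_N$ and of the sets $\NA_0\cap C$, over all neutral curves $C$. Then $K\subset\NA_0$, so $K\cap C=\NA_0\cap C$. By Theorem \ref{curve}, this set is connected and $K\subset S_N\cup\LF$. Each $\NA_0\cap C$ contains a neutral point, so it meets $S_N$. As in (1), Proposition \ref{principle} shows that $K$ is connected.

Finally, neutral points have $N$ Cremer cycles, so their Julia set is $\p^1$, and they are dense in $S_N$. Thus $S_N\cup\LF$ lies in the closure of the set of maps whose Julia set is $\p^1$.
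\end{proof}

\begin{proof}[Proof of the Corollary]
The space $\rat_d$ has finite fundamental group \cite{Se}, and the fibers of $\rat_d\to\M_d$ are connected. Hence every continuous map $\M_d\to\partial\D$ has a continuous argument. It follows that $\M_d$ is unicoherent: two closed connected sets which cover it have connected intersection.

Let $\Omega$ be a component of $\M_d\setminus S_1$. The closure of each of the other components meets the connected set $S_1$, so $\M_d\setminus\Omega$ is connected. Therefore $\partial\Omega=\overline\Omega\cap(\M_d\setminus\Omega)$ is connected.
\end{proof}

\subsection{Peak points: proof of Theorem \ref{tm3}.}

\begin{proposition}\label{peak}
If $f$ has exactly $j$ attracting cycles and is a local peak point of $\NA_j$, then $f\in S_N$ (and so $j=0$).
\end{proposition}

\begin{proof}
Otherwise $f\in S_k\setminus S_{k+1}$ for some $0\leq k<N$. Let $h$ be a peak function at $f$. Choose a small relatively compact neighborhood $U$ of $f$, disjoint from $S_{k+1}$, such that $h$ is defined near $\overline U$ and the $j$ attracting cycles persist there. On $\overline U$ put
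$$a_n=\prod_w\min(1,|w|),$$
where $w$ runs over the roots of $p_1,\ldots,p_n$, the multipliers of those $j$ cycles being omitted. The functions $a_n$ are continuous and decrease with $n$, and $\bigcap_n\{a_n=1\}=\NA_j\cap\overline U$.

On $\partial U$, the sequence $|h|a_n^n$ decreases to a limit which is everywhere less than $1$. By compactness, there are $n$ and $\delta>0$ such that $|h|a_n^n\leq1-\delta$ on $\partial U$. This function equals $1$ at $f$. Since $f\in S_k$, some neutral variety $Y$ of order $k$ contains a point of $U$ where $|h|a_n^n>1-\delta$.

Let $y\in Y\cap U$. A root of some $p_m$ which has modulus $1$ at $y$ is constant along $Y$ near $y$. Indeed, if it were not, the open mapping theorem would give it a value in $\partial\D$ different from $1$ and from the $k$ multipliers of $Y$. By Theorem \ref{Ga}, this would produce a point of $S_{k+1}$ in $U$.

So, on $Y$ near $y$, only the roots which lie in $\D$ at $y$ contribute to $a_n$, and their product is holomorphic. Thus $|h|a_n^n$ is locally the modulus of a holomorphic function on $Y\cap U$. Since $\dim Y>0$, this contradicts the maximum principle.
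\end{proof}

\begin{proof}[Proof of Theorem \ref{tm3}]
Local peak points of $\NA_0$ lie in $S_N$, by Proposition \ref{peak}. Conversely, let $f$ be a neutral point, with multipliers $\theta_1,\ldots,\theta_N$. The multipliers $w_i$ of these cycles are holomorphic near $f$, and $|w_i|\geq1$ on $\NA_0$. By Lemma \ref{neutral}(1), $f$ is an isolated solution of the equations $w_i=\theta_i$. Hence $\prod_i(1+\theta_i/w_i)/2$ is a peak function at $f$. Neutral points are dense in $S_N$, and the theorem follows.
\end{proof}

\subsection{Maps with few attracting cycles: proof of Theorem \ref{tm1}.}
The sets $\NA_j$ need not be compact, so the existence of peak points requires an argument.

\begin{proposition}\label{meets}
Every non-empty closed and open subset $B$ of $\NA_j$ meets $S_N$.
\end{proposition}

\begin{proof}
Replace $j$ by the least $j'$ with $B\cap\NA_{j'}\neq\emptyset$, and $B$ by $B\cap\NA_{j'}$. Then all maps in $B$ have exactly $j$ attracting cycles. By Theorem \ref{BuG}, we may assume that $B$ contains no flexible Latt\`es map.

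Let $W$ be the Zariski closure of $B$, and let $W_0$ be an irreducible component of $W$. Then $B\cap W_0$ is Zariski dense in $W_0$. By Theorem \ref{McM}, $\sigma$ is generically finite on $W_0$. So each coordinate $z_l$ satisfies on $W_0$ a polynomial equation whose coefficients are polynomials in $\sigma$ and whose leading coefficient does not vanish identically on $W_0$. Let $s_0$ be the product of these leading coefficients. For some integer $a$,
$$|s_0|(1+\|z\|)\leq C(1+\|\sigma\|)^a\quad\text{on }W_0.$$
Let $s_1$ be a polynomial in $z$, of degree $b$, which vanishes on the other components of $W$ but not on $W_0$. Then $s=s_1s_0^{b+2}$ does not vanish identically on $B$, and
$$|s|(1+\|z\|)^2\leq C'(1+\|\sigma\|)^{a(b+2)}\quad\text{on }W.$$

On $B$, let $\Pi$ be the product of the roots of $p_1,\ldots,p_{n_0}$ of modulus at least $1$. The number of attracting cycles is constant on $B$, so $\Pi$ extends holomorphically to a neighborhood of each point of $B$. Moreover $1+\|\sigma\|\leq C''|\Pi|$ on $B$. Therefore the continuous map
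$$\Phi=\frac{s}{\Pi^{a(b+2)}}\,(1,z_1,\ldots,z_M):B\longrightarrow\C^{M+1}$$
tends to $0$ at infinity, and $\|\Phi\|$ attains a positive maximum at some $f\in B$.

Put $h=\langle\Phi,\Phi(f)\rangle/\|\Phi(f)\|^2$. Then $h(f)=1$ and $|h|\leq1$ on $B$. Equality at a point forces $\Phi$ to be a non-zero multiple of $\Phi(f)$ there, and this happens only at $f$. Since $B$ is open in $\NA_j$, the map $f$ is a local peak point of $\NA_j$. Proposition \ref{peak} gives $f\in S_N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm1}]
Let $\NA_j=A\sqcup B$, with $A$ and $B$ closed. By Theorem \ref{curve}, Proposition \ref{principle} applies to $K=\NA_0$ and to the induced partition. So we may assume $S_N\subset A$. By Proposition \ref{meets}, $B$ is empty.
\end{proof}

\begin{thebibliography}{GOV}

\bibitem[BB1]{BB1} G. Bassanelli and F. Berteloot, \emph{Bifurcation currents in holomorphic dynamics on $\p^k$}, J. Reine Angew. Math. 608 (2007).

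\bibitem[BB2]{BB2} G. Bassanelli and F. Berteloot, \emph{Lyapunov exponents, bifurcation currents and laminations in bifurcation loci}, Math. Ann. 345 (2009).

\bibitem[BeG]{BeG} F. Berteloot and T. Gauthier, \emph{On the geometry of bifurcation currents for quadratic rational maps}, Ergodic Theory Dynam. Systems 35 (2015).

\bibitem[BH]{BH} B. Branner and J. H. Hubbard, \emph{The iteration of cubic polynomials, Part I}, Acta Math. 160 (1988).

\bibitem[BE]{BE} X. Buff and A. Epstein, \emph{Bifurcation measure and postcritically finite rational maps}, in Complex dynamics: families and friends, A K Peters, 2009.

\bibitem[BG]{BG} X. Buff and T. Gauthier, \emph{Perturbations of flexible Latt\`es maps}, Bull. Soc. Math. France 141 (2013).

\bibitem[CT]{CT} G. Cui and L. Tan, \emph{Hyperbolic-parabolic deformations of rational maps}, Sci. China Math. 61 (2018); arXiv:1501.01385.

\bibitem[DDL]{DDL} T. Darvas, E. Di Nezza and C. H. Lu, \emph{Log-concavity of volume and complex Monge--Amp\`ere equations with prescribed singularity}, Math. Ann. 379 (2021); arXiv:1807.00276.

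\bibitem[De]{De} L. DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. 326 (2003).

\bibitem[DP]{DP} L. DeMarco and K. Pilgrim, \emph{Polynomial basins of infinity}, Geom. Funct. Anal. 21 (2011).

\bibitem[DH]{DH} A. Douady and J. H. Hubbard, \emph{It\'eration des polyn\^omes quadratiques complexes}, C. R. Acad. Sci. Paris 294 (1982).

\bibitem[DL]{DL} D. Dudko and Y. Luo, \emph{Sierpinski carpet hyperbolic components of disjoint type are bounded}, arXiv:2509.25658.

\bibitem[Du]{Du} R. Dujardin, \emph{The supports of higher bifurcation currents}, Ann. Fac. Sci. Toulouse 22 (2013).

\bibitem[DF]{DF} R. Dujardin and C. Favre, \emph{Distribution of rational maps with a preperiodic critical point}, Amer. J. Math. 130 (2008).

\bibitem[E1]{E1} A. Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality}, Stony Brook IMS preprint, 1999.

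\bibitem[E2]{E2} A. Epstein, \emph{Bounded hyperbolic components of quadratic rational maps}, Ergodic Theory Dynam. Systems 20 (2000).

\bibitem[FS]{FS} J. E. Forn{\ae}ss and N. Sibony, \emph{Oka's inequality for currents and applications}, Math. Ann. 301 (1995).

\bibitem[G]{G} T. Gauthier, \emph{Higher bifurcation currents, neutral cycles and the Mandelbrot set}, Indiana Univ. Math. J. 63 (2014); arXiv:1304.0862.

\bibitem[GOV]{GOV} T. Gauthier, Y. Okuyama and G. Vigny, \emph{Hyperbolic components of rational maps: quantitative equidistribution and counting}, Comment. Math. Helv. 94 (2019); arXiv:1705.05276.

\bibitem[MSS]{MSS} R. Ma\~n\'e, P. Sad and D. Sullivan, \emph{On the dynamics of rational maps}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[Mc1]{Mc1} C. McMullen, \emph{Families of rational maps and iterative root-finding algorithms}, Ann. of Math. 125 (1987).

\bibitem[Mc2]{Mc2} C. McMullen, \emph{Complex dynamics and renormalization}, Princeton University Press, 1994.

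\bibitem[Mi1]{Mi1} J. Milnor, \emph{Dynamics in one complex variable}, third edition, Princeton University Press, 2006.

\bibitem[Mi2]{Mi2} J. Milnor, \emph{Hyperbolic components}, with an appendix by A. Poirier, Contemp. Math. 573 (2012).

\bibitem[NP]{NP} H. Nie and K. Pilgrim, \emph{Bounded hyperbolic components of bicritical rational maps}, arXiv:1903.08873.

\bibitem[Se]{Se} G. Segal, \emph{The topology of spaces of rational functions}, Acta Math. 143 (1979).

\bibitem[Sh]{Sh} M. Shishikura, \emph{On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987).

\bibitem[Si]{Si} J. H. Silverman, \emph{The arithmetic of dynamical systems}, Springer, 2007.

\bibitem[T]{T} L. Tan, \emph{On pinching deformations of rational maps}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\end{thebibliography}

\end{document}
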